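\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\newtheorem{const}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\LL}{\mathbb L}
\newcommand{\TT}{\mathbb T}
\newcommand{\VV}{\mathbb V}
\newcommand{\GG}{\mathrm G}
\newcommand{\sO}{\mathcal O}
\newcommand{\sG}{\mathcal G}
\newcommand{\sM}{\mathcal M}
\newcommand{\sY}{\mathcal Y}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fM}{\mathfrak M}
\newcommand{\Ov}{\widehat{\mathcal O}^{\mathrm{vir}}}
\newcommand{\sst}{\mathrm{ss}}
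\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Filt}{Filt}
\DeclareMathOperator{\Grad}{Grad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title[Virtual Non-Abelian Localization]{Virtual Non-Abelian Localization Formula for $(-2)$-Shifted Symplectic Stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a $K$-theoretic non-abelian localization formula for the Oh--Thomas virtual structure sheaf, extended to $(-2)$-shifted symplectic Artin stacks. The formula is integral and equivariant, and requires no quotient presentation, global resolution or smooth embedding. It supplies the localization theorem asked for by Karpov and Moreira. We deduce that quantization commutes with reduction under a weight condition, and we obtain a wall-crossing formula for Calabi--Yau fourfolds without framing functors.
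\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The virtual fundamental class \cite{BF} and the virtual structure sheaf \cite{Lee} of a moduli space are usually computed by localization, which expresses them through the virtual classes of smaller spaces. For torus actions this is the formula of Graber and Pandharipande \cite{GP}. Ravi and Sreedhar \cite{RS} proved a non-abelian version. They consider a proper action of a group $G$ on a scheme with an equivariant perfect obstruction theory, and assume a global resolution and a smooth embedding. They then decompose the virtual structure sheaf into contributions from the fixed loci of elements of $G$.

Both main hypotheses fail for moduli of sheaves on a Calabi--Yau fourfold. Strictly semistable sheaves give infinite stabilizers, so the action is not proper. The obstruction theory is self-dual instead of perfect, and the virtual structure sheaf is the square root class of Oh and Thomas \cite{OT}.

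The first difficulty, on its own, is understood. One replaces group elements by the one-parameter subgroups attached to a $\Theta$-stratification. The resulting formula is due to Teleman and Woodward \cite{TW} for smooth quotient stacks, and to Halpern-Leistner \cite{HL25} for quasi-smooth stacks. Beyond the quasi-smooth case, \cite{HL25} reduces the problem to finding a fundamental class and computing its contributions on the centers of the strata. Karpov and Moreira \cite{KM} built a theory of $K$-theoretic wall-crossing on the quasi-smooth formula. They identify a non-abelian localization theorem for $(-2)$-shifted symplectic stacks as the piece missing from an extension to fourfolds. In this paper we prove such a theorem.

Fix a linear algebraic group $H$ over $\C$, possibly trivial. By a \emph{symplectic stack} we mean a derived Artin $1$-stack $X$ of finite presentation over $BH$, with affine diagonal and a $(-2)$-shifted symplectic form \cite{PTVV} relative to $BH$. Working over $BH$ makes all the results $H$-equivariant.

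The square roots of line bundles used in \cite{OT} need not exist in the $K$-theory of an Artin stack, even after inverting $2$. Following Kuhn \cite{Kuhn}, we use Clifford modules instead. A \emph{spinor system} $\Sigma$ is a compatible family of such modules (Definition \ref{def:spinor}), and a spin structure is a special case. In even virtual dimension there is always a canonical spin structure on a $\mu_2$-gerbe over a double cover of $X$ (Proposition \ref{prop:cover}). To $\Sigma$ we attach a $\Z/2$-graded coherent sheaf $\Ov_X(\Sigma)$.

\begin{thm}[see Theorem \ref{thm:main}]\label{intro:main}
Let $X$ be a symplectic stack with a spinor system $\Sigma$, and let $g:X\to B$ be a morphism over $BH$. Suppose that $X$ has a $\Theta$-stratification relative to $B$ whose semistable locus $X^{\sst}$ and centers $Z_\alpha$ are cohomologically proper over $B$. Then each $Z_\alpha$ is a symplectic stack with a canonical spinor system $\Sigma_\alpha$. For every perfect complex $F$ on $X$,
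\[
g_*\bigl(F\cdot\Ov_X(\Sigma)\bigr)=g_*\bigl(F\cdot\Ov_{X^{\sst}}(\Sigma)\bigr)+\sum_\alpha g_*\bigl(F\cdot\Sym(\LL_\alpha^-)\cdot\Ov_{Z_\alpha}(\Sigma_\alpha)\bigr)
\]
in $\GG_0(B)$.
\end{thm}

Here $\LL_\alpha^-$ is the negative weight part of $\LL_X|_{Z_\alpha}$, and only finitely many of its symmetric powers contribute. When $B$ is a point, the properness hypothesis holds if $X^{\sst}$ and the $Z_\alpha$ have proper good moduli spaces. The theorem is then an identity of integers. If $X$ has even virtual dimension but no spin structure, the theorem still applies to its spin cover (Remark \ref{rem:cover}).

For a spin structure, $\Sigma_\alpha$ has the weight of a square root of $\det\LL_\alpha^-$. This gives the following.

\begin{cor}[see Corollary \ref{cor:QR}]
\textup{(Quantization commutes with reduction.)} Suppose further that $\Sigma$ is a spin structure, and that for all $\alpha$ the weights of $F|_{Z_\alpha}$ are less than $-\frac12\wt(\det\LL_\alpha^-)$. Then
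\[
g_*\bigl(F\cdot\Ov_X(\Sigma)\bigr)=g_*\bigl(F\cdot\Ov_{X^{\sst}}(\Sigma)\bigr).
\]
\end{cor}

The main examples are the stacks $\fM^\sigma_\gamma$ of $\sigma$-semistable complexes of class $\gamma$ on a smooth projective Calabi--Yau fourfold. For non-standard hearts these do not come with quotient presentations, which is why we avoid global hypotheses.

\begin{cor}[see Corollary \ref{cor:WC}]\label{intro:WC}
\textup{(Wall-crossing.)} Suppose that $\fM_\gamma^{\sigma_0}$ is of finite type with affine diagonal. Suppose that the $\sigma$-Harder--Narasimhan filtrations define a $\Theta$-stratification of it, with centers $\prod_i\fM^\sigma_{\gamma_i}$ that have proper good moduli spaces. Then for every spinor system $\Sigma$ and perfect complex $F$,
\begin{multline*}
\chi\bigl(\fM_\gamma^{\sigma_0},F\cdot\Ov(\Sigma)\bigr)\\
=\sum_{\gamma_\bullet}\chi\Bigl(\prod_i\fM^\sigma_{\gamma_i},\ F\cdot\Sym\Bigl(\bigoplus_{i<j}\RHom(\mathcal E_j,\mathcal E_i)^\vee[-1]\Bigr)\cdot\Ov(\Sigma_{\gamma_\bullet})\Bigr).
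\end{multline*}
Here $\gamma_\bullet$ runs over the Harder--Narasimhan types, including the type $(\gamma)$ of the semistable locus, and the $\mathcal E_i$ are the universal objects.
\end{cor}

This is the fourfold analogue of the dominant wall-crossing formula of \cite{KM}. We do not develop the corresponding $K$-Hall algebra or its logarithmic invariants here.

The proof in the quasi-smooth case filters the derived structure sheaf, which is itself the virtual class. No such description is available for $\Ov_X$. We instead write $\Ov_X$ as the value of a spinor operator on the intrinsic normal cone, and define this operator without global choices. A two-parameter deformation computes the specialization of $\Ov_X$ to the normal bundle of a center. What remains is an identity between two operators. It can be checked after a projective base change, and a Chow lemma then supplies global resolutions.

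Several other works are closely related. Torus localization for Oh--Thomas classes is proved in \cite{OT} and \cite{Park21}. Bojko, Kuhn, Liu and Thimm \cite{BKLT} use it to prove wall-crossing for fourfolds in the presence of framing functors. They also report that Karpov, Moreira and collaborators are developing an approach by non-abelian localization. Spin structures on quadratic complexes, their gerbe, and the lift of the Oh--Thomas class to a sheaf are due to Kuhn \cite{Kuhn}; see also \cite{CO}. The underlying periodic complexes go back to \cite{PV}. We give a self-contained treatment in the form needed for Artin stacks. Our two-parameter deformation is a form of the one in \cite{KKP}, and specialization to the normal bundle of a fixed locus is the method of \cite{AKLPR}.

\subsubsection*{\bf Outline of the paper}
Section \ref{sec:prelim} fixes notation and proves three preliminary lemmas. In Section \ref{sec:sheaf} we construct the spinor operator and the virtual structure sheaf, and prove the specialization formula. In Section \ref{sec:loc} we construct the spinor systems on the centers and prove Theorem \ref{intro:main} and its corollaries.

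\section{Preliminaries}\label{sec:prelim}

This section collects what we need about deformation spaces, $\Theta$-strata and the resolution property.

\subsection{Notations and conventions}
We work over $\C$. A \emph{stack} is an algebraic $1$-stack of finite type with affine diagonal. A \emph{derived stack} is of finite presentation and has a stack as its truncation. A \emph{higher stack} is an Artin $n$-stack locally of finite type. Coherent sheaves, schematic closures and the Grothendieck group $\GG_0$ always refer to classical truncations. The class of a $\Z/2$-graded sheaf is its even part minus its odd part.

Amplitude means cohomological Tor-amplitude. For $X$ over $BH$, the complexes $\TT_X$ and $\LL_X$ are taken relative to $BH$. For a perfect complex $E$ on $Y$, let $\VV(E)$ be the classical higher stack of its sections. It is smooth over $Y$ if $E$ has amplitude $\le0$, and it equals $Y$ if $E$ has amplitude $\ge1$.

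Morphisms of stacks have finite cohomological dimension \cite{DG}. A morphism $g$ is \emph{cohomologically proper} if all $R^ig_*$ preserve coherence, and then it induces a map $g_*$ on $\GG_0$. For a function $u$ on a higher stack, put
\[
u^![\sG]=[\sG/u\sG]-[\ker(u:\sG\to\sG)]\in\GG_0(\{u=0\}).
\]
For a stack $Y$, homotopy invariance \cite[\S2]{RS} shows that the restrictions $u^!$ and $(u-1)^!$ from $\GG_0(Y\times\A^1_u)$ to $\GG_0(Y)$ agree.

\subsection{Deformation spaces}
If $a$ is a function on a derived scheme $T$, write $T_a$ for its derived zero locus. For a morphism $Y\to X$ of derived stacks, define $D_{Y/X}$ over $\A^1_a$ by
\[
D_{Y/X}(T)=X(T)\times_{X(T_a)}Y(T_a).
\]
We use the following facts from \cite{HKR}.
\begin{enumerate}
\item The truncation of $D_{Y/X}$ is a higher stack. It equals $X\times\Gm$ over $\Gm$, and its fibre over $0$ is $\VV(\TT_{Y/X}[1])$.
\item If $Y\to X$ is a closed immersion, then $D_{Y/X}$ is affine over $X\times\A^1$.
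\item The schematic closure of $X\times\Gm$ is the deformation to the intrinsic normal cone.
\end{enumerate}
For $X$ over $BH$, let $M_X\subset D_{X/BH}$ be this closure. Its fibre over $0$ is the intrinsic normal cone $\fC_X$, which comes with a closed immersion $\tau_X:\fC_X\to\VV(\TT_X[1])$.

If $X$ is symplectic, then $E_X:=\TT_X[1]$ carries a non-degenerate symmetric form $q$, and hence has amplitude $[-2,2]$. The next lemma is known in the settings of \cite{OT} and \cite{Park24}. We include a short proof.

\begin{lem}\label{lem:isotropic}
If $X$ is a symplectic stack, the function $q(\tau_X)$ on $\fC_X$ is zero.
\end{lem}

\begin{proof}
After a smooth base change, $H$ is trivial. Take a smooth chart $\Spec R\to X$, where $R$ is a semi-free dg algebra. Denote its generators of degree $0$ by $x_i$ and those of degree $-1$ by $y_j$. Put $s_j=dy_j$ and $I=(s_j)\subset\C[x]$. The normal cones of such ideals $I$ form a smooth cover of $\fC_X$.

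The symplectic form pulls back to a cocycle $\omega$ of degree $0$ in the second step of the Hodge filtration on the completed de Rham complex of $R$. Let $\sum q_{jk}(x)\,d_{\rm dR}y_j\,d_{\rm dR}y_k$ be its component quadratic in the $d_{\rm dR}y_j$ with coefficients in $\C[x]$. Up to a nonzero constant, $q(\tau_X)$ pulls back to the class of $\sum q_{jk}s_js_k$ in $I^2/I^3$.

The uncompleted de Rham algebra of $R$ is free on the generators of $R$ and their total differentials. It therefore has a dg algebra map to $\Omega^\bullet_{\C[x]}$ that fixes the $x_i$ and kills the other generators of $R$. This map sends $d_{\rm dR}y_j$ to $-s_j$, and it kills $d_{\rm dR}z$ for generators $z$ of degree $\le-2$. Hence it extends from the Hodge completion to the $I$-adic completion.

The image of $\omega$ is a formal function $h$ with $h\equiv\sum q_{jk}s_js_k$ modulo $I^3$. It has zero differential and vanishes on $V(I)$. In characteristic zero this forces $h=0$.
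\end{proof}

\subsection{$\Theta$-strata}\label{sec:theta}
We follow \cite{HL14} and \cite[\S2.1]{HL25}. Let $\Theta=[\A^1/\Gm]$, where the coordinate has weight $-1$. Let $\Filt(Y)$ and $\Grad(Y)$ be the stacks of maps from $\Theta$ and $B\Gm$ to a stack or derived stack $Y$. Their evaluation maps to $Y$ are representable and separated.

A \emph{$\Theta$-stratum} is an open substack $S\subset\Filt(Y)$ on which evaluation at $1$ is a closed immersion. By separatedness, $S$ is also closed in $\Filt(Y)$. It has a \emph{center} $Z\subset\Grad(Y)$, a projection $\pi:S\to Z$, and a section $Z\to S$. The center carries a central $\Gm$, which defines an open immersion $Z\to\Filt(Z)$. It also splits every complex on $Z$ by weights, as $E=E_-\oplus E_0\oplus E_+$.

Given $g:Y\to B$, the stratum is \emph{relative to $B$} if the central $\Gm$ maps trivially to the automorphism groups of $B$. Then $g|_S=g|_Z\circ\pi$, and $R(g|_Z)_*$ kills all nonzero weights. For a derived stratum relative to $BH$, one has
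\begin{equation}\label{eq:cotangent}
\LL_Z=(\LL_Y|_Z)_0,\qquad \LL_{Z/S}=(\LL_Y|_Z)_-[1],\qquad \LL_{S/Y}|_Z=(\LL_Y|_Z)_+[1]
\end{equation}
by \cite[Lemmas 1.3.2 and 1.5.5]{HL20}. A \emph{$\Theta$-stratification} is a chain of open substacks $Y^{\sst}=Y_0\subset\dots\subset Y_m=Y$, together with $\Theta$-strata $S_\alpha\subset Y_\alpha$ whose complements are the $Y_{\alpha-1}$.

We need the following finiteness statement for arbitrary coherent sheaves on singular stacks. Compare \cite{HL20,HL25}.

\begin{lem}\label{lem:finite}
Let $g:Y\to B$ be a morphism of stacks. Let $S\subset Y$ be a $\Theta$-stratum relative to $B$ whose center is cohomologically proper over $B$. For every coherent sheaf $\sG$ on $Y$, the complex $Rg_*R\underline\Gamma_S\sG$ is bounded with coherent cohomology. Its class defines a homomorphism
\[
\chi_S:\GG_0(Y)\to\GG_0(B).
\]
\end{lem}

\begin{proof}
Boundedness follows from finite cohomological dimension. By \cite[Theorem 2.1.1]{HL20}, there is a smooth surjection $[\Spec R/\Gm]\to Y$ along which $S$ induces the tautological stratum $[\Spec\bar R/\Gm]$. Here $\bar R=R/I$, and $I$ is generated by the elements of positive weight. The weights of a coherent sheaf on $S$ will mean those of the corresponding $\bar R$-module. They are bounded above.

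Step 1: We show that for $\sG$ coherent on $S$, each $R^jg_*\sG$ is coherent, and is zero if $\sG$ has negative weights. The scheme $T=\Spec\bar R_0$ is smooth and surjective over $Z$. Put $S_T=S\times_ZT$. The action of $\Theta$ on $S$ gives an action of the monoid $\A^1$ on $S_T$, under which $0$ retracts $S_T$ onto $T$.

The map $\Spec\bar R\to S_T$ is equivariant. It is smooth along $T$, because $\Omega_{T/Z}$ is the weight zero summand of $\Omega_{\Spec\bar R/S}|_T$. Since both sides contract to $T$, it is smooth and surjective everywhere. The terms of its \v Cech nerve are affine and contract to $T$. Their coordinate rings are therefore finitely generated and non-positively graded, with weight zero part $\bar R_0$.

It follows that each weight summand of $R^j\pi_*\sG$ is coherent, and that no weight exceeds the top weight of $\sG$. Now apply $R(g|_Z)_*$.

Step 2: Let $\sG$ be coherent on $Y$, and let $\mathcal I$ be the ideal of $S$. Then $R\underline\Gamma_S\sG$ is the colimit of the complexes $R\mathcal Hom(\sO/\mathcal I^n,\sG)$. By Step 1 it suffices to show that, for fixed $j$ and $n\gg0$, the module $\Ext^j_R(I^n/I^{n+1},\sG)$ has negative weights.

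The module $\bigoplus_nI^n/I^{n+1}$ is finite over a polynomial ring $\bar R[y_1,\dots,y_r]$, where each $y_i$ has degree $1$ and positive weight. Choose a bigraded free resolution with finitely generated terms. Its part of degree $n$ is a free $\bar R$-resolution of $I^n/I^{n+1}$. The $i$th term of this resolution has generators of weight at least $n-c_i$, with $c_i$ independent of $n$. The finite $\bar R$-module $\Ext_R^k(\bar R,\sG)$ has weights at most some $c'_k$. By the change of rings spectral sequence, the weights of $\Ext^j_R(I^n/I^{n+1},\sG)$ are at most $\max_{i+k=j}(c_i+c'_k)-n$.
\end{proof}

\subsection{A Chow lemma}
A stack has the \emph{resolution property} if every coherent sheaf is a quotient of a vector bundle. For other Chow lemmas for stacks see \cite{Rydh}. The last step below is the standard argument for Adams stacks; see \cite{Sch}.

\begin{lem}\label{lem:chow}
For every integral stack $Y$ there is a projective birational morphism $Y'\to Y$, where $Y'$ is integral and has the resolution property.
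\end{lem}

\begin{proof}
Choose a smooth surjection $p:U\to Y$ with $U$ affine. The map $p$ is affine. Let $\mathcal F\subset p_*\sO_U$ be a coherent subsheaf that generates this algebra. Then $U$ is closed in the open part $\{h\ne0\}$ of $\mathbb P=\operatorname{Proj}\Sym(\mathcal F\oplus\sO h)$.

The closure of $U$ in $\mathbb P$ is flat over a dense open substack of $Y$. There it defines a section of the relative Hilbert scheme of $\mathbb P$. Let $Y'$ be the schematic closure of this section, and let $\bar p:\bar U'\to Y'$ be the universal family.

The open part $\{h\neq0\}$ of $\bar U'$ equals $U'=U\times_YY'$, because both are flat over $Y'$ and they agree generically. Thus, for $p':U'\to Y'$, we have
\[
p'_*\sO_{U'}=\operatorname{colim}_nW_n,\qquad W_n=\bar p_*\sO(n).
\]
The sheaves $W_n$ are vector bundles for $n\gg0$.

Let $\sG$ be coherent on $Y'$. A line bundle on $Y'$ that is ample over $Y$ becomes ample on $U'$. After twisting, we may therefore assume that $p'^*\sG$ is generated by finitely many sections. Each section lies in
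\[
\Gamma(Y',\sG\otimes p'_*\sO_{U'})=\operatorname{colim}_n\operatorname{Hom}(W_n^\vee,\sG),
\]
and it is in the image of the pullback of the corresponding map $W_n^\vee\to\sG$. The sum of these maps is surjective, since $p'$ is faithfully flat.
\end{proof}

\section{Virtual structure sheaves and specialization}\label{sec:sheaf}

In this section we attach an operator on coherent sheaves to an isotropic section of a quadratic complex. We use it to define $\Ov_X$, and then compute how $\Ov_X$ specializes to a normal bundle.

\subsection{Resolutions of quadratic complexes}
A \emph{quadratic complex} on a stack $Y$ is a perfect complex $E$ of amplitude $[-2,2]$ with a non-degenerate form $q:\Sym^2E\to\sO$. An \emph{isotropic object} is a map of perfect complexes $P\to E$ with a null-homotopy of $q|_P$. Isotropic objects form an $\infty$-category.

Let $P^\perp$ be the fibre of $E\to P^\vee$. The null-homotopy lifts $P\to E$ to $P^\perp$. The restriction of $q$ to $P^\perp$ descends to a non-degenerate form on the cofibre $V_P=P^\perp/P$. This is algebraic surgery; see \cite{Herm}.

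\begin{defn}
A \emph{resolution} of $E$ is an isotropic object $P$ of amplitude $[1,2]$ such that $E/P$ has amplitude $\le0$. An \emph{enlargement} is a morphism $P\to P'$ of resolutions such that $P'/P=K^\vee[-1]$ for a vector bundle $K$. Let $\Res(E)$ be the $\infty$-category of resolutions and enlargements.
\end{defn}

For a resolution, the triangle $V_P\to E/P\to P^\vee$ shows that $V_P$ has amplitude $\le0$. Being self-dual, $V_P$ is an orthogonal vector bundle. For an enlargement, the chain $P\to P'\to P'^\perp\to P^\perp$ gives exact sequences
\begin{equation}\label{eq:reduction}
0\to K\to P'^\perp/P\to V_P\to0,\qquad 0\to P'^\perp/P\to V_{P'}\to K^\vee\to0.
\end{equation}
The forms on $V_P$ and $V_{P'}$ have the same pullback to $P'^\perp/P$. So $K$ is an isotropic subbundle of $V_{P'}$, with $K^\perp=P'^\perp/P$ and $K^\perp/K=V_P$.

\begin{lem}\label{lem:res}
Let $E$ be a quadratic complex on $Y$.
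\begin{enumerate}
\item If $Y$ has the resolution property, then $E$ has a resolution.
\item If $Y$ is an affine scheme, the classifying space of $\Res(E)$ is simply connected and has the $\mathbb F_2$-homology of a point.
\end{enumerate}
If $E$ is graded by nonzero weights and $q$ has weight zero, the same holds for resolutions graded by nonzero weights.
\end{lem}

\begin{proof}
(1) Since $Y$ has affine diagonal, we may compute in the derived category of quasi-coherent sheaves \cite[Appendix C]{HNR}. Represent $E$ by a bounded complex $V$ of vector bundles. There is a quasi-isomorphism $W\to V$, with $W$ a complex of vector bundles in degrees $\le2$, such that $E\to E^\vee$ is represented by a chain map $W\to V^\vee$. The symmetrization of the resulting pairing on $W$ represents $q$. For degree reasons it vanishes on the subcomplex $[W^1\to W^2]$, which is therefore a resolution.

(2) Call a space \emph{negligible} if it is nonempty and connected and has the $\mathbb F_2$-homology of a point. We use the following observation.
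\begin{itemize}
\item[$(*)$] Let $M$ be a complex of $\C$-vector spaces with cohomology in degrees $\le-2$. Then the space of paths between any two points of $\Omega^\infty M$ is negligible.
\end{itemize}
Indeed, this space is a product of connected rational Eilenberg--MacLane spaces.

Fix a resolution $P^\circ=[W^1\to W^2]$, and let $C=W^2[-2]\to P^\circ$. This is an isotropic object by restriction. For any resolution $P$, the lifts of $C\to E$ to $P$ form a negligible space, by $(*)$ applied to $\RHom(C,E/P)$. For each lift, the identifications of the two null-homotopies on $C$ form a negligible space, by $(*)$ applied to $\RHom(\Sym^2C,\sO)[-1]$. Hence the space of morphisms of isotropic objects $C\to P$ is negligible.

Given such a morphism, $P/C$ has amplitude $[1,1]$, because $H^2(C)$ surjects onto $H^2(P)=H^2(E)$. Put $P^\sharp=P\sqcup_CP^\circ$. The cofibre of
\[
\Sym^2P\sqcup_{\Sym^2C}\Sym^2P^\circ\to\Sym^2P^\sharp
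\]
is $(P/C)\otimes(P^\circ/C)$, a vector bundle in degree $2$. By $(*)$, the extensions to $P^\sharp$ of the given null-homotopies form a negligible space. Each extension makes $P^\sharp$ a resolution that enlarges both $P$ and $P^\circ$.

Let $\mathcal R$ be the $\infty$-category of resolutions equipped with a morphism from $C$ and such an extension. The functor $\mathcal R\to\Res(E)$ is a right fibration followed by a left fibration, both with negligible fibres. On classifying spaces it is therefore bijective on $\pi_0$, surjective on $\pi_1$, and an isomorphism on $\mathbb F_2$-homology. The natural transformations $P\to P^\sharp\leftarrow P^\circ$ show that it is also null-homotopic. This proves (2).

In the graded case, use graded complexes and maps of weight zero throughout. In (1), discard the weight zero part of $W$, which is acyclic.
\end{proof}

\subsection{Spinor systems}
A \emph{Clifford bundle} for an orthogonal bundle $V$ is a $\Z/2$-graded vector bundle $\Sigma$ with an odd action of $V$ satisfying $v^2=q(v,v)$. For an isotropic subbundle $K\subset V$, let $\Sigma^K$ be the subbundle annihilated by $K$. It is a Clifford bundle for $K^\perp/K$. Locally $V=(K\oplus K^\vee)\oplus K^\perp/K$, and then $\Sigma=\Lambda(K^\vee)\otimes\Sigma^K$.

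\begin{defn}\label{def:spinor}
A \emph{spinor system} $\Sigma$ on $E$ assigns a Clifford bundle $\Sigma_P$ for $V_P$ to every affine scheme $T$ of finite type over $Y$ and every resolution $P$ of $E|_T$. It also includes isomorphisms for base change in $T$, and isomorphisms $\Sigma_P\simeq(\Sigma_{P'})^K$ for enlargements, all compatible with composition. A spinor system on a symplectic stack $X$ is one on $E_X$.
\end{defn}

By descent, $\Sigma_P$ is defined for a resolution $P$ over any stack mapping to $Y$.

Suppose that $E$ has even rank. Call a Clifford bundle $\Sigma$ \emph{irreducible} if it has rank $2^{\rk V/2}$. In that case the bilinear forms $\beta$ on $\Sigma$ with $\beta(vs,s')=\beta(s,vs')$ form a line bundle. Let $\delta(\Sigma)$ be its dual.

Let $\xi_1,\dots,\xi_m\in V$ lift a local basis of $K^\vee$, and let $\varepsilon$ be the parity operator. Then $\beta(s,(\xi_1\varepsilon)\cdots(\xi_m\varepsilon)s')$ is a form of the same kind on $\Sigma^K$. This gives an isomorphism
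\begin{equation}\label{eq:delta}
\delta(\Sigma^K)\simeq\delta(\Sigma)\otimes\det K.
\end{equation}
Here and in Construction \ref{const:induced}, we order Clifford products to match the additivity isomorphisms of determinants. The resulting isomorphisms are then transitive in $K$.

For an enlargement we have $\det P'=\det P\otimes\det K$. So \eqref{eq:delta} identifies the lines $\delta(\Sigma_P)\otimes\det P$ for varying $P$. A \emph{spin structure} is a system of irreducible Clifford bundles with compatible trivializations of these lines. The next result is the analogue of Kuhn's gerbe \cite{Kuhn}.

\begin{prop}\label{prop:cover}
If $E$ has even rank, its spin structures form a stack $\widetilde Y\to Y$ that is a $\mu_2$-gerbe over an \'etale double cover of $Y$.
\end{prop}

\begin{proof}
Let $T$ be affine over $Y$ and let $P$ be a resolution on $T$. Consider the groupoid of irreducible Clifford bundles $\Sigma_P$ with a trivialization of $\delta(\Sigma_P)\otimes\det P$. \'Etale locally $V_P$ is hyperbolic. There are then two such objects up to local isomorphism, differing by parity, and their automorphism group is $\mu_2$.

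Enlargements induce equivalences between these groupoids, so they form a local system on $\Res(E|_T)$. By Lemma \ref{lem:res}(2), this space is simply connected and has no second cohomology with coefficients in $\mu_2(T)$. An object given for one $P$ therefore extends to all resolutions, uniquely up to unique isomorphism. By uniqueness, these extensions are compatible with base change.
\end{proof}

\subsection{The virtual structure sheaf}

\begin{const}\label{const:operator}
Let $\Sigma$ be a spinor system on $E$. Let $\sY$ be a higher stack with a morphism $\tau:\sY\to\VV(E)$ such that $q(\tau)=0$. Define the zero locus of $\tau$ by
\[
\sY^\tau=\sY\times_{\VV(E)}Y.
\]
In general it is not a substack of $\sY$. To a coherent sheaf $\sG$ on $\sY$ we attach a $\Z/2$-graded coherent sheaf $\mathsf S(\tau,\sG)$ on $\sY^\tau$.

First suppose given a resolution $P$. Let $\sY_P$ be the stack of lifts of $\tau$ to $P^\perp$. It is a torsor over $\sY$ under $\VV(P^\vee[-1])$, hence smooth over $\sY$. It carries an isotropic section $\tau_P$ of $V_P$. The zero locus of $\tau_P$ parametrizes lifts of $\tau$ to $P$. Since $\VV(P)=Y$, this zero locus is $\sY^\tau$, independently of $P$.

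Let $\sG_P$ be the pullback of $\sG$ to $\sY_P$. Clifford multiplication gives a $2$-periodic complex $(\Sigma_P\otimes\sG_P,\tau_P)$. The relation $v\tau_P+\tau_Pv=2q(v,\tau_P)$ shows that its cohomology is killed by the ideal of $\sY^\tau$. We define $\mathsf S(\tau,\sG)$ to be this cohomology.

Let $P\to P'$ be an enlargement. By \eqref{eq:reduction}, the map $p:\sY_{P'}\to\sY_P$ is the $K$-torsor of lifts of $\tau_P$ to $K^\perp$. The inclusion $\Sigma_P\subset\Sigma_{P'}$ therefore gives a chain map
\begin{equation}\label{eq:knorrer}
(\Sigma_P\otimes\sG_P,\tau_P)\to p_*(\Sigma_{P'}\otimes\sG_{P'},\tau_{P'}).
\end{equation}
Locally the target is the tensor product of the source with the Koszul complex $\Lambda(K^\vee)\otimes\Sym(K^\vee)$. The inclusion of the constants in this Koszul complex is a homotopy equivalence. So \eqref{eq:knorrer} is locally a homotopy equivalence. These maps are natural in $\sG$ and compatible with composition.

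For each smooth affine chart $T\to Y$, we have obtained a functor from $\Res(E|_T)$ to the groupoid of $\Z/2$-graded coherent sheaves on $\sY^\tau\times_YT$. Since $\Res(E|_T)$ is simply connected, the values of this functor are canonically identified. The identifications commute with flat base change, so the sheaves descend to $\sY^\tau$.

A short exact sequence of sheaves $\sG$ gives an exact hexagon. We therefore obtain a homomorphism
\[
e_\Sigma(\tau):\GG_0(\sY)\to\GG_0(\sY^\tau).
\]
If $\sY\to Y$ factors through a stack $Y'$, the pullbacks of $E$ and $\Sigma$ to $Y'$ define the same operator.
\end{const}

\begin{lem}\label{lem:operator}
The operator $e_\Sigma(\tau)$ commutes with:
\begin{enumerate}
\item pushforward along any projective morphism $\rho:\sY'\to\sY$;
\item the map $u^!$, for any function $u$ on $\sY$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), work on a chart with a resolution, and take the hyper-direct image of the periodic complex along $\rho$. It is killed by the ideal of $\sY^\tau$. It is the abutment of two spectral sequences, whose second pages are $R^i\rho_*\mathsf S(\tau,\sG)$ and $\mathsf S(\tau,R^i\rho_*\sG)$. Only finitely many $i$ occur. The map \eqref{eq:knorrer} induces isomorphisms of both spectral sequences from the second page on. They therefore descend as in Construction \ref{const:operator}, and we compare their Euler characteristics.

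For (2), argue in the same way with the complex $u:\sG\to\sG$ in place of $R\rho_*\sG$. The abutment is killed by $u^2$. By d\'evissage the resulting identity holds on $\{u=0\}$.
\end{proof}

\begin{defn}
Let $X$ be a symplectic stack with a spinor system $\Sigma$. By Lemma \ref{lem:isotropic}, the section $\tau_X$ is isotropic. Its zero locus is closed in $X$. The \emph{virtual structure sheaf} is
\[
\Ov_X(\Sigma)=\mathsf S(\tau_X,\sO_{\fC_X}).
\]
We use the same notation for its class in $\GG_0(X)$.
\end{defn}

This definition commutes with restriction to open substacks. If $X$ is a quasi-projective derived scheme, then $(\fC_X)_P\subset V_P$ is the isotropic cone of \cite{OT}. For a spin structure, our periodic complex is then the spinor complex through which \cite{Kuhn} lifts the Oh--Thomas class.

\subsection{The specialization formula}
Let $f:Z\to X$ be a separated representable morphism from a derived stack to a symplectic stack. The truncation of $D_{Z/X}$ is then a stack. Indeed, it is quasi-compact because its parts over $0$ and $\Gm$ are. Its diagonal over $X\times\A^1$ is the Weil restriction of the closed immersion $Z\to Z\times_XZ$, and is therefore affine \cite{HKR}.

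Let $N=\VV(\TT_{Z/X}[1])$ be the fibre of $D_{Z/X}$ over $0$. Let $\tau_f$ be the composite $\fC_Z\to\fC_X\to\VV(E_X)$. It is isotropic, and its zero locus is closed in
\[
\VV(\TT_Z[1])\times_{\VV(E_X)}X=N.
\]

\begin{thm}\label{thm:special}
There is a class $\xi\in\GG_0(D_{Z/X})$ whose restrictions to the fibres over $1$ and $0$ are, respectively,
\[
\Ov_X(\Sigma)\in\GG_0(X)\qquad\text{and}\qquad e_\Sigma(\tau_f)[\sO_{\fC_Z}]\in\GG_0(N).
\]
\end{thm}

\begin{proof}
For $T$ over $BH\times\A^2_{t,u}$, put
\[
\mathbb D(T)=X(T_{tu})\times_{X(T_u)}Z(T_u),
\]
where points are taken over $BH$. This is a fibre product of pullbacks of $D_{X/BH}$ and $D_{Z/BH}$, so its truncation is a higher stack. Over $\{tu\ne0\}$ it equals $BH\times\Gm^2$. Let $\sM$ be the schematic closure of this open part.

The first projection $\mathbb D\to D_{X/BH}$ covers the map $(t,u)\mapsto tu$, and it sends $\sM$ into $M_X$. So $\sY=\sM\cap\{tu=0\}$ maps to $\fC_X$. By Lemma \ref{lem:isotropic}, this gives an isotropic section $\tau:\sY\to\VV(E_X)$.

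When $tu=0$ on $T$, the zero section of $\VV(E_X)$ is the map $X(T)\to X(T_{tu})$. Hence $\sY^\tau$ is closed in the stack with points $X(T)\times_{X(T_u)}Z(T_u)$. That is,
\[
\sY^\tau\subset D_{Z/X}\times_{\A^1_u}\{tu=0\}.
\]
The right side is $D_{Z/X}$ over $\{t=0\}$, and it is $N\times\A^1_t$ over $\{u=0\}$. Define
\[
\xi=e_\Sigma(\tau)[\sO_\sM/t]\in\GG_0(D_{Z/X}),\qquad
\eta=e_\Sigma(\tau)[\sO_\sM/u]\in\GG_0(N\times\A^1_t).
\]

Both $t$ and $u$ are nonzerodivisors on $\sO_\sM$. So $u^![\sO_\sM/t]$ and $t^![\sO_\sM/u]$ both equal the class of the Koszul complex of $(t,u)$. Lemma \ref{lem:operator} and homotopy invariance now give
\[
u^!\xi=t^!\eta=(t-1)^!\eta.
\]

Where $u\neq0$, the scheme $T_u$ is empty, and $\sM$ is the flat pullback of $M_X$ along $tu$. Thus $(u-1)^!\xi=\Ov_X(\Sigma)$. Where $t\ne0$, we have $T_u=T_{tu}$, and $\sM$ is the flat pullback of $M_Z$ along $u$. At $(t,u)=(1,0)$ the section $\tau$ is $\tau_f$. Thus $(t-1)^!\eta=e_\Sigma(\tau_f)[\sO_{\fC_Z}]$.
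\end{proof}

\section{Virtual structure sheaves and non-abelian localization}\label{sec:loc}

In this section we apply Theorem \ref{thm:special} to the center of a stratum. Until \S\ref{sec:main} we fix a symplectic stack $X$, a spinor system $\Sigma$, a perfect complex $F$, and a morphism $g:X\to B$ to a stack over $BH$. We also fix a $\Theta$-stratum $S\subset X$ relative to $B$, whose center $f:Z\to X$ is cohomologically proper over $B$. We write $g$ for all the induced maps to $B$, and $F$ for all the pullbacks of $F$.

\subsection{Induced spinor system}
Decompose $f^*E_X=E_-\oplus E_0\oplus E_+$ by weights. The form is non-degenerate on $E_0$ and identifies $E_-$ with $E_+^\vee$. By \eqref{eq:cotangent} we have $E_0=\TT_Z[1]$, so the pulled back form makes $Z$ a symplectic stack. The form also identifies $\LL_X$ with $E_X[1]$, so
\[
\LL^-:=(f^*\LL_X)_-=E_-[1].
\]
Since $S\to X$ is a closed immersion, \eqref{eq:cotangent} shows that $E_+$ has amplitude $\le1$.

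\begin{const}\label{const:induced}
Let $T$ be affine over $Z$, and let $P$ be a resolution of $E_0|_T$. Choose a graded resolution $Q=Q_-\oplus Q_+$ of $(E_-\oplus E_+)|_T$. Then $V_Q=V_-\oplus V_+$, and both summands are isotropic. Define
\[
(\Sigma_Z)_P=\det(Q_+)\otimes(\Sigma_{P\oplus Q})^{V_+}.
\]
Here $\det(Q_+)$ has parity $\rk Q_+$, and the tensor product is graded. This is a Clifford bundle for $V_P$.

Let $Q\to Q'$ be an enlargement, with isotropic subbundle $K_-\oplus K_+\subset V'_-\oplus V'_+$. Then $\det Q'_+=\det Q_+\otimes\det K_-$. Inside $\Sigma_{P\oplus Q'}$, the bundle $(\Sigma_{P\oplus Q})^{V_+}$ is the annihilator of $K_-\oplus(V'_+\cap K_-^\perp)$. So Clifford multiplication gives an isomorphism
\[
\det(K_-)\otimes(\Sigma_{P\oplus Q'})^{V'_+}\xrightarrow{\ \sim\ }(\Sigma_{P\oplus Q})^{V_+}
\]
of Clifford bundles for $V_P$. These isomorphisms are transitive, and they commute with base change and with enlargements of $P$. By the graded case of Lemma \ref{lem:res}(2), the bundle $(\Sigma_Z)_P$ is canonically independent of $Q$. We obtain a spinor system $\Sigma_Z$ on $Z$.
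\end{const}

\subsection{Deformation of the stratum}
The normal bundle of $f$ is $N=N_+\times_ZN_-$, where $N_\pm=\VV(E_\pm[-1])$. By \eqref{eq:cotangent}, the fibre of $D_{Z/S}$ over $0$ is $N_+$.

\begin{lem}\label{lem:stratum}
The map $D_{Z/S}\to D_{Z/X}$ is a $\Theta$-stratum relative to $B\times\A^1$, with center $Z\times\A^1$.
\end{lem}

\begin{proof}
Every function $a$ on $\Theta\times T$ comes from $T$, and $(\Theta\times T)_a=\Theta\times T_a$. Hence
\[
\Filt(D_{Z/X})=D_{\Filt(Z)/\Filt(X)},
\]
and similarly for $\Grad$. The open immersions $Z\to\Filt(Z)$ and $S\to\Filt(X)$ make $D_{Z/S}$ an open substack of this stack. Its center is $D_{Z/Z}=Z\times\A^1$.

The evaluation map $D_{Z/S}\to D_{Z/X}$ is a base change of $S\times\A^1\to D_{S/X}$. The latter is a closed immersion, because $S\to X$ is one and $D_{S/X}$ is affine over $X\times\A^1$.
\end{proof}

By Lemma \ref{lem:finite}, we have a homomorphism $\chi_{D_{Z/S}}:\GG_0(D_{Z/X})\to\GG_0(B\times\A^1)$. Applied to sheaves on the fibre over $0$, the same lemma defines $\chi_{N_+}:\GG_0(N)\to\GG_0(B)$. Local cohomology and pushforward commute with taking the cone of multiplication by a function on $\A^1$. Apply $\chi_{D_{Z/S}}$ to $F\cdot\xi$, with $\xi$ as in Theorem \ref{thm:special}, and compare the fibres over $1$ and $0$. We get
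\begin{equation}\label{eq:linear}
\chi_S\bigl(F\cdot\Ov_X(\Sigma)\bigr)=\chi_{N_+}\bigl(F\cdot e_\Sigma(\tau_f)[\sO_{\fC_Z}]\bigr).
\end{equation}

We now evaluate the right side, with $[\sO_{\fC_Z}]$ replaced by an arbitrary class. This generality is what allows us to use the Chow lemma.

\begin{prop}\label{prop:linear}
For every $c\in\GG_0(\fC_Z)$,
\[
\chi_{N_+}\bigl(F\cdot e_\Sigma(\tau_f)c\bigr)=g_*\bigl(F\cdot\Sym(\LL^-)\cdot e_{\Sigma_Z}(\tau_Z)c\bigr).
\]
\end{prop}

The right side is a finite sum, because $\Sym^k(\LL^-)$ has weights at most $-k$ and $g_*$ kills nonzero weights.

\begin{proof}
Step 1: We reduce to the case where global resolutions exist. For each integral closed substack of $Z$, choose a modification $Z'$ as in Lemma \ref{lem:chow}. Let $\rho:\fC_Z\times_ZZ'\to\fC_Z$ be the projection. If $\sG$ is a coherent sheaf on the part of $\fC_Z$ over this integral substack, then $[\sG]-\rho_*[\rho^*\sG]$ is a combination of sheaves supported over a smaller closed substack. By noetherian induction, the images of the maps $\rho_*$ generate $\GG_0(\fC_Z)$.

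Both sides of the formula commute with $\rho_*$. This follows from Lemma \ref{lem:operator}(1), the projection formula, and the compatibility of local cohomology with pushforward. So we may work over one $Z'$, with $c=[\sG]$ for a coherent sheaf $\sG$ on $\sY=\fC_Z\times_ZZ'$.

The inertia of $Z'$ is a closed subgroup of the pullback of the inertia of $Z$. It contains the central $\Gm$ generically, hence everywhere, as $Z'$ is reduced. By Lemma \ref{lem:res}(1), there exist on $Z'$ a resolution $P$ of $E_0$ and a graded resolution $Q$ of $E_-\oplus E_+$.

Step 2: We embed the normal bundle in a vector bundle stack. Let $p:A=\VV(Q^\vee[-1])\to Z'$. Then $A=A_+\times_{Z'}A_-$, where $A_\pm=\VV(Q_\mp^\vee[-1])$. Since $H^2(Q_+)=H^2(E_+)=0$, the factor $A_-$ is a vector bundle, and $\det A_-=\det Q_+$. Thus $A_+$ is closed in $A$.

The stack $A$ parametrizes lifts of the zero section of $E_-\oplus E_+$ to $Q^\perp$. By Construction \ref{const:operator}, it carries an isotropic section $d$ of $V_Q$, whose zero locus is $N\times_ZZ'$. This zero locus meets $A_+$ in $N_+\times_ZZ'$.

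The preimage of $Z\subset\Filt(Z)$ in $\Filt(Z')$ is $Z'$. Its preimage in $\Filt(A)$ consists of the sections of non-negative weight, so it is $A_+$. Hence $A_+\subset A$ is a $\Theta$-stratum with center $Z'$. By Lemma \ref{lem:finite}, the map $\chi_{A_+}$ is defined on all of $\GG_0(A)$. We may therefore compute the left side after pushing forward to $A$.

Step 3: We compute the class of $\mathsf S(\tau_f,\sG)$ in $\GG_0(A)$. We have $\tau_f=(\tau_Z,0)$, so $\sY_{P\oplus Q}=\sY_P\times_{Z'}A$, with section $((\tau_Z)_P,d)$. Put $\Sigma^\flat=(\Sigma_{P\oplus Q})^{V_+}$, so that $\Sigma_{P\oplus Q}=\Lambda(V_-)\otimes\Sigma^\flat$. Let $c^\flat\in\GG_0(Z')$ be the class of the cohomology of $(\Sigma^\flat\otimes\sG_P,(\tau_Z)_P)$.

On $\sY_P\times_{Z'}A\times\A^1_s$, the section $((\tau_Z)_P,sd)$ is isotropic, and its zero locus is closed in $A\times\A^1$. The associated periodic complex thus defines a class in $\GG_0(A\times\A^1)$. The argument of Lemma \ref{lem:operator}(2) computes its restrictions to $s=1$ and $s=0$. These agree, so
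\[
e_\Sigma(\tau_f)c=p^*\bigl(\Lambda_{-1}(V_-)\cdot c^\flat\bigr)\quad\text{in }\GG_0(A).
\]

Step 4: In characteristic zero, the pushforward of $\sO_{A_+}$ to $Z'$ is $\Sym(Q_-[1])$. Combining this with the local cohomology of a vector bundle along its zero section gives
\begin{equation}\label{eq:localcoh}
Rp_*R\underline\Gamma_{A_+}\sO_A=\Sym(Q_-[1])\otimes\Sym(A_-)\otimes\det(Q_+)[-\rk A_-].
\end{equation}
We conclude that
\begin{align*}
\chi_{N_+}\bigl(F\cdot e_\Sigma(\tau_f)c\bigr)
&=^1\chi_{A_+}\bigl(p^*(F\cdot\Lambda_{-1}(V_-)\cdot c^\flat)\bigr)\\
&=^2g_*\bigl(F\cdot\Sym(Q_-[1]\oplus V_-[1]\oplus A_-)\cdot(-1)^{\rk Q_+}\det(Q_+)\cdot c^\flat\bigr)\\
&=^3g_*\bigl(F\cdot\Sym(\LL^-)\cdot e_{\Sigma_Z}(\tau_Z)c\bigr).
\end{align*}
Here $=^1$ is given by Steps 2 and 3, and $=^2$ by \eqref{eq:localcoh} and the projection formula. For $=^3$, Construction \ref{const:induced} gives $e_{\Sigma_Z}(\tau_Z)c=(-1)^{\rk Q_+}\det(Q_+)\cdot c^\flat$. Moreover, $\LL^-=E_-[1]$ has a filtration with graded pieces $Q_-[1]$, $V_-[1]$ and $Q_+^\vee[1]=A_-[2]$. All of these have negative weights, so the two symmetric algebras have the same class in each weight.
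\end{proof}

\subsection{Virtual non-abelian localization formula}\label{sec:main}

\begin{thm}\label{thm:main}
Let $X$ be a symplectic stack with a spinor system $\Sigma$, and let $g:X\to B$ be a morphism to a stack over $BH$. Suppose given a $\Theta$-stratification of $X$ relative to $B$, such that $X^{\sst}$ and the centers $Z_\alpha$ are cohomologically proper over $B$. Let $\Sigma_\alpha$ be the spinor system on $Z_\alpha$ given by Construction \ref{const:induced}. Then $g$ is cohomologically proper. For every perfect complex $F$ on $X$,
\[
g_*\bigl(F\cdot\Ov_X(\Sigma)\bigr)=g_*\bigl(F\cdot\Ov_{X^{\sst}}(\Sigma)\bigr)+\sum_\alpha g_*\bigl(F\cdot\Sym(\LL_\alpha^-)\cdot\Ov_{Z_\alpha}(\Sigma_\alpha)\bigr)
\]
in $\GG_0(B)$.
\end{thm}

\begin{proof}
We use induction on the number of strata. Let $S$ be the last stratum, let $Z$ be its center, and let $j:U\to X$ be its complement. For a coherent sheaf $\sG$ there is a triangle
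\[
R\underline\Gamma_S\sG\to\sG\to Rj_*j^*\sG.
\]
By Lemma \ref{lem:finite} and the induction hypothesis, $g$ is cohomologically proper, and
\[
g_*\bigl(F\cdot\Ov_X(\Sigma)\bigr)=g_*\bigl(F\cdot\Ov_U(\Sigma)\bigr)+\chi_S\bigl(F\cdot\Ov_X(\Sigma)\bigr).
\]
By \eqref{eq:linear} and Proposition \ref{prop:linear} with $c=[\sO_{\fC_Z}]$, the last term is $g_*(F\cdot\Sym(\LL^-)\cdot\Ov_Z(\Sigma_Z))$.
\end{proof}

\begin{remk}\label{rem:cover}
Suppose that $X$ has even virtual dimension. The stack $\widetilde X$ of Proposition \ref{prop:cover} is \'etale over $X$. It is therefore a symplectic stack, and it has a tautological spin structure.

Double covers of $\Theta\times T$ come from $T$. The same holds for $\mu_2$-gerbes after pullback along the squaring map of $\Theta$, and their sections are then determined on $\{1\}\times T$. So, once all weights are doubled, a $\Theta$-stratification of $X$ lifts to $\widetilde X$, with centers $Z_\alpha\times_X\widetilde X$. Theorem \ref{thm:main} thus applies to $\widetilde X$ and to every perfect complex on it, without any spin or orientability assumption on $X$.
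\end{remk}

\begin{cor}\label{cor:QR}
In Theorem \ref{thm:main}, let $\Sigma$ be a spin structure. Then $\Ov_{Z_\alpha}(\Sigma_\alpha)$ has pure weight $\frac12\wt(\det\LL^-_\alpha)$ on each connected component of $Z_\alpha$. Consequently, the term of $Z_\alpha$ vanishes if the weights of $F|_{Z_\alpha}$ are less than $-\frac12\wt(\det\LL_\alpha^-)$.
\end{cor}

\begin{proof}
Pull back along $T\times B\Gm\to Z_\alpha$, where $T$ is a smooth affine chart. Choose $P$ of weight zero. Then $\Gm$ acts trivially on the cone, so it suffices to find the weight $w$ of the irreducible Clifford bundle $(\Sigma_\alpha)_P$. The line $\delta(\Sigma_{P\oplus Q})\otimes\det(P\oplus Q)$ is trivial. By \eqref{eq:delta},
\[
2w=\wt\delta((\Sigma_\alpha)_P)=2\wt\det Q_++\wt\det V_+-\wt\det Q.
\]
Since $\det E_-=\det Q_-\otimes\det V_-\otimes(\det Q_+)^{-1}$, this equals $-\wt\det E_-=\wt\det\LL_\alpha^-$. The vanishing follows because $\Sym(\LL^-_\alpha)$ has non-positive weights.
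\end{proof}

\begin{cor}\label{cor:WC}
Under the hypotheses of Corollary \ref{intro:WC}, the wall-crossing formula stated there holds. Suppose that $\Sigma$ is a spin structure. Let $(\gamma_1,\dots,\gamma_n)$ be a type with $n\ge2$ and filtration weights $w_1>\dots>w_n$. Its term vanishes if the weights of $F$ on its center are less than
\[
-\tfrac12\sum_{i<j}(w_i-w_j)\,\chi(\gamma_i,\gamma_j).
\]
In particular, $\chi(\Ov(\Sigma))$ is the same for $\fM_\gamma^{\sigma_0}$ and $\fM_\gamma^\sigma$ if $\chi(\gamma_i,\gamma_j)<0$ for all $i\ne j$ in all types.
\end{cor}

\begin{proof}
The derived moduli stack of perfect complexes on a Calabi--Yau fourfold is $(-2)$-shifted symplectic \cite{PTVV}. Its tangent complex at $\bigoplus\mathcal E_i$ is $\bigoplus_{i,j}\RHom(\mathcal E_j,\mathcal E_i)[1]$, and the summand indexed by $(i,j)$ has weight $w_i-w_j$. Hence
\[
\LL^-=\bigoplus_{i<j}\RHom(\mathcal E_j,\mathcal E_i)^\vee[-1],\qquad
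\wt\det\LL^-=\sum_{i<j}(w_i-w_j)\chi(\gamma_i,\gamma_j).
\]
Now apply Theorem \ref{thm:main} and Corollary \ref{cor:QR}, with $B$ a point.
\end{proof}

\begin{remk}
Suppose that $\Sigma$ is a spin structure and that the factors $\fM^\sigma_{\gamma_i}$ have spin structures $\Sigma_i$. On resolutions of the form $\bigoplus P_i$, the systems $\Sigma_{\gamma_\bullet}$ and $\boxtimes_i\Sigma_i$ are both irreducible. They therefore differ by a $\Z/2$-graded line bundle $J$, which is globally defined by Lemma \ref{lem:res}(2). The intrinsic normal cone of a product is the product of the cones, so
\[
\Ov(\Sigma_{\gamma_\bullet})=J\otimes\boxtimes_i\,\Ov(\Sigma_i).
\]
The wall-crossing formula thus expresses the invariants for $\sigma_0$ through the virtual structure sheaves of the stacks $\fM^\sigma_{\gamma_i}$.
\end{remk}

\end{document}
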